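\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\h}{\mathfrak h}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Hamiltonian perturbations of the KdV equation]{Hamiltonian perturbations of the periodic KdV equation and the stability time of finite-energy solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Hamiltonian perturbations of size $\eps$ of the KdV equation on the circle, such as
\[
u_t=-u_{xxx}+6uu_x+\eps\,\partial_x f_u(x,u),
\]
and we ask for how long the actions of \emph{all} solutions starting in a ball of the energy space stay close to their initial values. Using a description of the Hessian of the KdV Hamiltonian by period integrals, we prove stability for times $o(\eps^{-1}\log(1/\eps)/\log\log(1/\eps))$, with no smallness, non-resonance or finite-gap assumption on the data. We then prove that, for perturbations of any given finite smoothness, this time is optimal up to the power of the logarithm. Finally, we show that no time $\eps^{-1-b}$ with $b>0$ is valid for all analytic perturbations.
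\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the long-time behaviour of the solutions of
\begin{equation}\label{eq-intro}
u_t=-u_{xxx}+6uu_x+\eps\,\partial_x\nabla P(u),\qquad x\in\mathbb T=\R/\Z,\qquad \int_{\mathbb T}u\,\dd x=0,
\end{equation}
where $\eps>0$ is small and $P$ is a Hamiltonian, the model case being $P(u)=\int_{\mathbb T}f(x,u)\,\dd x$. For $\eps=0$ the equation is integrable and its actions $I=(I_n)_{n\ge1}$ are conserved. For $\eps>0$ they move with speed $O(\eps)$, so they are trivially stable as long as $|t|\ll\eps^{-1}$. In finite dimension, if the integrable Hamiltonian is convex, Nekhoroshev's theorem \cite{Ne} replaces this time by an exponentially long one, for every initial datum. It is a basic open question what remains of this statement for \eqref{eq-intro}; we refer to \cite{HK} for a survey of the perturbation theory of KdV.

The available results restrict the initial data. KAM theory preserves most finite-gap tori \cite{KP,Ku}. Long-time stability holds near most finite-gap tori \cite{KMo} and for typical small data \cite{BeG}. The averaging theorems of \cite{Hu13,Hu15}, which concern times of order $\eps^{-1}$, apply to data that are typical with respect to suitable measures. A different line of work uses convexity instead of non-resonance. Bambusi and G\'erard \cite{BG} obtained exponential times for perturbations of the Benjamin--Ono equation, and Huang \cite{Hu26} has recently proved long-time stability of the KdV actions. Both papers consider data close to a finite-gap torus. For arbitrary data, we are not aware of any improvement of the trivial time.

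The aim of this paper is to determine the stability time for arbitrary data in the energy space, up to a power of $\log(1/\eps)$. The positive half of the answer is the following (see Theorem~\ref{th-main} and Remark~\ref{rem-local} for the precise statement).

\begin{theorem}\label{th-1}
For every solution of \eqref{eq-intro} starting in a given ball of $H^1$,
\[
\|I(t)-I(0)\|_{\ell^2}\le C\,(1+\eps|t|)\,\frac{\log\log(1/\eps)}{\log(1/\eps)}
\qquad\text{for}\quad |t|\le \frac{c}{\eps}\,\frac{\log(1/\eps)}{\log\log(1/\eps)} .
\]
\end{theorem}

In particular, the averaging principle holds for Hamiltonian perturbations of KdV with no exceptional set of data. The gain over the trivial time is only logarithmic, but this is in the nature of the problem (see Theorem~\ref{th-drift}).

\begin{theorem}\label{th-2}
Fix a ball of $H^1$ and an order of smoothness. There are perturbations $P_\eps$, uniformly bounded in that smoothness class, and solutions starting in the ball whose actions change by an amount of order one within time $\eps^{-1}(\log(1/\eps))^{C}$. For every $b>0$, the same happens within time $\eps^{-1-b}$ for a uniformly analytic family of perturbations.
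\end{theorem}

Theorem~\ref{th-1} rests on a non-degeneracy property of the nonlinear part $H^*$ of the KdV Hamiltonian. This function is concave \cite{KK}, as a consequence of the finite-gap results of \cite{BK,Kr}. It is strictly concave near the origin \cite{KMMT} and on an open dense set \cite{KM}. Since we cannot prevent a solution from moving along an exceptional set, we need a uniform bound, and no explicit expression of $H^*$ is available. We follow the idea used for central force problems by Boscaggin, Dambrosio and Feltrin \cite{BDF}: the Hessian in the actions is computed from the Jacobian of some period integrals with respect to more accessible first integrals, and is then controlled by estimates on these integrals. Here the first integrals are the Marchenko--Ostrovskii heights \cite{MO}. This is done in Section~\ref{sec-2}, with the estimates postponed to Appendix~\ref{app}.

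In Section~\ref{sec-3} we prove Theorem~\ref{th-1}. We use Lochak's periodic approximation of the frequencies \cite{Lo}, applied to a number of modes that grows as $\eps\to0$. The other modes are not averaged and the solution is not confined. We only show that it crosses small balls of the action space slowly.

In Section~\ref{sec-4} we prove Theorem~\ref{th-2}. With about $\log(1/\eps)$ excited modes, a slowly turning curve of length about $1/\eps$ fits in the phase space without coming back close to itself. A perturbation concentrated along this curve forces a solution to follow it. The use of auxiliary degrees of freedom as a clock goes back to the examples of Herman, Marco and Sauzin \cite{MS}.

\section{Preliminaries on the KdV equation}\label{sec-2}

\subsection{Birkhoff coordinates}

Let $H^s_0$ be the Sobolev space of real functions on $\mathbb T$ with zero mean. Let $\h^s$ be the space of complex sequences with $|z|_s^2=\sum_{n\ge1}n^{2s}|z_n|^2<\infty$, regarded as a real Hilbert space. We write $\|\cdot\|$ for the norm of $\ell^2$, and $\ell^2_+$ for its cone of non-negative sequences. We use the following two results.

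\begin{itemize}
\item[(F1)] (\cite{KP,KMT}) There is a canonical map $\Phi\colon u\mapsto z$ which is a real analytic diffeomorphism $H^s_0\to\h^{s+1/2}$ for every $s\ge-1$. In these coordinates the Hamiltonian vector field of a function $G$ is $(i\,\partial G/\partial\bar z_n)_n$. Writing $z_n=\sqrt{I_n}\,e^{i\theta_n}$, one has
\[
\mathcal M:=\frac12\int_{\mathbb T}u^2=\sum_n2\pi nI_n,\qquad
H:=\int_{\mathbb T}\Bigl(\frac{u_x^2}2+u^3\Bigr)=\sum_n(2\pi n)^3I_n+H^*(I).
\]
\item[(F2)] (\cite[Theorem~1.1]{KMMT}) The function $H^*$ extends analytically to a complex neighbourhood of $\ell^2_+$ in $\ell^2$. Moreover $\nabla H^*(0)=0$ and $\dd^2H^*(0)=-6\,\mathrm{Id}$.
\end{itemize}
The frequencies are $\omega_n(I)=(2\pi n)^3+\partial_{I_n}H^*(I)$. For $r>0$ we set
\[
B_r=\{z: |z|_{3/2}\le r\},\qquad \mathcal I_r=\Bigl\{I\in\ell^2_+:\sum_n n^3I_n\le r^2\Bigr\}.
\]
Both sets are convex. The first is compact in $\h^{1/2}$ and the second in $\ell^2$. In particular, the derivatives of $H^*$ are bounded on $\mathcal I_r$.

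\subsection{Period integrals and non-degeneracy}

The tool we need is the following.

\begin{proposition}\label{prop-conc}
For every $r>0$ there is $c_0>0$ such that $\dd^2H^*(I)(J,J)\le-c_0\|J\|^2$ for all $I\in\mathcal I_r$ and $J\in\ell^2$.
\end{proposition}

We recall some classical facts on Hill's operator (see \cite{KP,MO,KMMT}). Let $I_1,\dots,I_m>0$ and $I_n=0$ for $n>m$, and take $u=\Phi^{-1}((\sqrt{I_n})_n)$. Let $F(\lambda)$ be one half of the discriminant of $-\partial_x^2+u$. It is entire of order $1/2$ in $\lambda$ and analytic in $I\in(0,\infty)^m$. The zeros of $F^2-1$ are $\lambda_0<\lambda_1^-\le\lambda_1^+<\cdots$, and the gap $g_n=[\lambda_n^-,\lambda_n^+]$ is non-trivial exactly for $n\le m$. The zeros of $F'$ are simple, one in each $g_n$; we call them $\mu_n$. On $g_n$ put $v=\operatorname{arccosh}|F|$, and let $h_n=v(\mu_n)$ be the $n$-th height. Then
\[
I_n=\frac2\pi\int_{g_n}v\,\dd\lambda .
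\]

The quasi-momentum $k$, which satisfies $\cos k=F$, is holomorphic on the complement $\mathcal D$ of $(-\infty,\lambda_0]\cup g_1\cup\dots\cup g_m$. One has
\[
k'(\lambda)=\frac{\prod_{n\le m}(\lambda-\mu_n)}{2\sqrt{(\lambda-\lambda_0)\prod_{n\le m}(\lambda-\lambda_n^-)(\lambda-\lambda_n^+)}},\qquad k(\lambda\pm i0)=\pi n\pm iv(\lambda)\ \text{ on } g_n .
\]
At infinity there is a convergent expansion
\begin{equation}\label{eq-exp}
k(\lambda)=\lambda^{1/2}\Bigl(1-\frac{\mathcal M}{4\lambda^2}-\frac{H}{16\lambda^3}+\cdots\Bigr).
\end{equation}
If $\Gamma_n$ is a counter-clockwise loop around $g_n$, then
\begin{equation}\label{eq-per}
\oint_{\Gamma_n}k\,\dd\lambda=-i\pi I_n .
\end{equation}

We introduce the matrix of period integrals
\[
A_{jn}=-\frac2\pi\int_{g_j}\frac{v'(\lambda)}{\lambda-\mu_n}\,\dd\lambda,\qquad 1\le j,n\le m.
\]
Up to positive factors in its columns, it is the Jacobian of the actions with respect to the heights. Clearly $A_{nn}>0$, while an integration by parts gives
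\begin{equation}\label{eq-off}
A_{jn}=-\frac2\pi\int_{g_j}\frac{v(\lambda)}{(\lambda-\mu_n)^2}\,\dd\lambda<0\qquad(j\ne n).
\end{equation}
The next lemma is proved by a residue computation of a kind that is familiar in finite-gap theory (cf.~\cite{BK,Kr}).

\begin{lemma}\label{lem-hess}
The matrix $A$ is invertible, and $e=A^{-1}I$ satisfies $e_n\ge I_n/A_{nn}$. For $J\in\R^m$ and $\xi=A^{-1}J$,
\[
\dd^2H^*(I)(J,J)=-48\sum_{n\le m}e_n\,v''(\mu_n)^2\,\xi_n^2 .
\]
\end{lemma}

\begin{proof}
Let $\partial$ be the derivative with respect to $I$ in the direction $J$, at fixed $\lambda$. Put
\[
\phi_J=-\frac{\partial k}{k'}=-\frac{\partial F}{F'} .
\]
For $n>m$ we have $F(\mu_n)=(-1)^n$ identically in $I$, so $\partial F(\mu_n)=0$. Hence $\phi_J$ has at most simple poles, located at $\mu_1,\dots,\mu_m$. By \eqref{eq-exp},
\begin{equation}\label{eq-phi}
\phi_J=\frac{\partial\mathcal M}{2\lambda}+\frac{\partial H}{8\lambda^2}+O(\lambda^{-3}).
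\end{equation}
Therefore $\phi_J=\sum_{n\le m}\xi_n/(\lambda-\mu_n)$ for some $\xi\in\R^m$ with $\sum_n\xi_n=\pi\sum_jjJ_j$. Integrating $\partial v=-v'\phi_J$ over $g_j$, we find $J=A\xi$.

It follows that $A$ is invertible and that $\pi\sum_j jA_{jn}=1$ for each $n$. By \eqref{eq-off}, we can then write $jA_{jn}=(\mathrm{Id}-S)_{jn}\,nA_{nn}$, where $S$ has non-negative entries and column sums less than $1$. The Neumann series shows that $A^{-1}$ has non-negative entries. Thus $e\ge0$, and $A_{nn}e_n=I_n+\sum_{j\ne n}|A_{nj}|e_j\ge I_n$.

Now put $\phi=\phi_J$ and $\chi=\partial\phi+\phi\phi'$. This is a rational function with poles only at $\mu_1,\dots,\mu_m$. Since $\mathcal M$ is linear in $I$, \eqref{eq-phi} gives $\chi=\partial^2H/(8\lambda^2)+O(\lambda^{-3})$. Differentiating $\partial k=-k'\phi$, we get
\begin{equation}\label{eq-chi}
\chi k'=(k'\phi^2)'-\partial^2k .
\end{equation}
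By \eqref{eq-per}, $\oint_{\Gamma_n}\chi k'\,\dd\lambda=0$. Again by \eqref{eq-per}, both $\lambda k'$ and $\phi_Ik'$ have integral $i\pi I_n$ along $\Gamma_n$, where $\phi_I=\sum_n e_n/(\lambda-\mu_n)$. Hence
\[
\Omega(\lambda)=\int_{\lambda_0}^\lambda(t-\phi_I(t))\,k'(t)\,\dd t
\]
is single-valued on $\mathcal D$, and $\Omega\sim\lambda^{3/2}/3$ at infinity.

Both $\Omega$ and $k'$ change sign across $(-\infty,\lambda_0)$. So $\Omega\chi k'$ is holomorphic outside the gaps, and it equals $\partial^2H/(48\lambda)+O(\lambda^{-2})$ at infinity. Consequently
\[
\frac{\partial^2H}{48}=\sum_{n\le m}\frac1{2\pi i}\oint_{\Gamma_n}\bigl(\Omega-\Omega(\lambda_n^-)\bigr)\chi k'\,\dd\lambda .
\]
Both $\Omega-\Omega(\lambda_n^-)$ and $k'$ change sign across $g_n$, and their product is bounded at the endpoints. Thus the $n$-th integrand is meromorphic near $g_n$, with its only pole at $\mu_n$.

We compute the residue with the continuations from the upper half-plane. In \eqref{eq-chi}, $\partial^2k$ is regular at $\mu_n$, and $k'\phi^2$ has a simple pole with residue $k''(\mu_n)\xi_n^2$. Since $\Omega'(\mu_n)=-e_nk''(\mu_n)$, the required residue is
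\[
-\Omega'(\mu_n)k''(\mu_n)\xi_n^2=e_nk''(\mu_n)^2\xi_n^2=-e_nv''(\mu_n)^2\xi_n^2 .
\]
As $\partial^2H=\partial^2H^*$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-conc}]
First let $I\in\mathcal I_{r+1}$ be as above, and $J\in\R^m$. Then $\|u\|_{L^2}$ is bounded in terms of $r$. By the standard bounds on the fundamental solutions of Hill's equation, so is $\sup_{\lambda\ge\lambda_0}|F|$, and hence so are the heights. Lemma~\ref{lem-hess} and Lemma~\ref{lem-est} give
\[
-\dd^2H^*(I)(J,J)\ge8\sum_n\sigma_n^2\xi_n^2\ge c_0\|J\|^2,
\]
with $c_0>0$ depending only on $r$. Every point of $\mathcal I_r$ is an $\ell^2$-limit of such $I$, with $m\to\infty$. By (F2), the inequality passes to the limit for finitely supported $J$, and then extends to all $J\in\ell^2$.
\end{proof}

\section{The main result}\label{sec-3}

In Birkhoff coordinates, with $G=P\circ\Phi^{-1}$, equation \eqref{eq-intro} becomes
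\begin{equation}\label{eq-main}
\dot z_n=i\omega_n(I)z_n+\eps X_n(z),\qquad X_n=i\,\frac{\partial G}{\partial\bar z_n}.
\end{equation}
By a \emph{solution} we mean a continuous curve in $\h^{3/2}$, defined on an interval containing $0$, which satisfies \eqref{eq-main} componentwise and conserves $H+\eps G$. Given $R>0$, we assume that
\begin{itemize}
\item[$(h_G)$] \emph{$G$ is of class $\mathcal C^1$ on $\h^{3/2}$ and, for all $z,z'\in B_{2R}$,}
\[
|G(z)|\le1,\qquad |X(z)|_{1/2}\le1,\qquad |X(z)-X(z')|_{-1/2}\le|z-z'|_{1/2}.
\]
\end{itemize}
The vector field $X$ is thus allowed to lose one derivative. We set
\[
\eta(\eps)=\frac{\log\log(1/\eps)}{\log(1/\eps)}.
\]

\begin{theorem}\label{th-main}
For every $R>0$ there exist $c,C,\eps^*>0$ with the following property. Assume $(h_G)$ and $0<\eps<\eps^*$, and let $z$ be a solution of \eqref{eq-main} with $z(0)\in B_R$. Then, at all times $t$ of its interval of definition with $\eps|t|\le c/\eta(\eps)$, we have $z(t)\in B_{2R}$ and
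\begin{equation}\label{eq-est}
\|I(t)-I(0)\|+\Bigl||z(t)|_{3/2}^2-|z(0)|_{3/2}^2\Bigr|\le C(1+\eps|t|)\,\eta(\eps).
\end{equation}
\end{theorem}

\begin{proof}
All constants depend only on $R$. We treat $t\ge0$, the other case being identical. Put
\[
Y_n(z)=2\operatorname{Re}(\bar z_nX_n(z))=-\partial_{\theta_n}G(z),
\]
so that $\dot I=\eps Y(z)$. By $(h_G)$ and the Cauchy--Schwarz inequality, for $z,z'\in B_{2R}$,
\begin{equation}\label{eq-Y}
\|Y(z)\|\le C,\qquad \|Y(z)-Y(z')\|\le C|z-z'|_{1/2}.
\end{equation}
Let $M$ be the largest integer with $M^{2M}\le\eps^{-1/4}$. Then $1/M\le C\eta(\eps)$. In Steps 1--3 we work on a time interval on which $z(t)\in B_{2R}$.

\smallskip
\emph{Step 1. A periodic frequency vector.}
Fix $t_0$ and put $I^0=I(t_0)$. By Dirichlet's theorem, there are integers $1\le T\le M^{2M}$ and $p_1,\dots,p_M$ with
\[
|T\omega_n(I^0)-2\pi p_n|\le\frac{2\pi}{M^2},\qquad n\le M.
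\]
Define $\tilde\omega_n=2\pi p_n/T$ for $n\le M$ and $\tilde\omega_n=\omega_n(I^0)$ for $n>M$. Put
\[
\varrho=\frac1{MT},\qquad \beta=\tilde\omega-\omega(I^0),\qquad\text{so that}\quad\|\beta\|\le\frac{2\pi\varrho}{\sqrt M}.
\]
Suppose that $t_1>t_0$ is the first time at which $\|I(t_1)-I^0\|=\varrho$. We claim that
\begin{equation}\label{eq-claim}
\varrho\le \frac{C\eps(t_1-t_0)}{M}.
\end{equation}

Consider, along the solution,
\[
\mathcal L=H^*(I^0)+\nabla H^*(I^0)\cdot(I-I^0)-H^*(I)+\beta\cdot(I-I^0).
\]
We have $\mathcal L(t_0)=0$. By Proposition~\ref{prop-conc}, for small $\eps$,
\begin{equation}\label{eq-L}
\mathcal L(t_1)\ge\frac{c_0}2\varrho^2-\frac{2\pi\varrho^2}{\sqrt M}\ge\frac{c_0}4\varrho^2.
\end{equation}
Moreover $\dot{\mathcal L}=\eps\,b\cdot Y(z)$, where $b(t)=\tilde\omega-\omega(I(t))$. On $[t_0,t_1]$ we have $\|b\|\le C\varrho$ and $\|\dot b\|\le C\eps$.

\smallskip
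\emph{Step 2. Averaging.}
Let $\Pi$ be the projection on the first $M$ coordinates, and $\mathcal R_sz=(e^{is\tilde\omega_n}z_n)_n$. The map $s\mapsto\mathcal R_s\Pi z$ is $T$-periodic. Define
\[
\overline G(z)=\frac1T\int_0^TG(\mathcal R_s\Pi z)\,\dd s,\qquad
\overline Y(z)=\frac1T\int_0^TY(\mathcal R_s\Pi z)\,\dd s=-\partial_\theta\overline G(z).
\]
These functions are invariant under $\mathcal R_s\Pi$, and $\overline Y$ satisfies \eqref{eq-Y}. Also $\overline Y_n=0$ for $n>M$, and $\tilde\omega\cdot\overline Y=0$. Hence
\[
\frac{\dd}{\dd t}\overline G(z)=-\omega(I)\cdot\overline Y(z)+O(\eps)=b\cdot\overline Y(z)+O(\eps),
\]
and therefore
\begin{equation}\label{eq-diff}
\frac{\dd}{\dd t}\bigl(\mathcal L-\eps\overline G(z)\bigr)=\eps\,b\cdot\bigl(Y(z)-\overline Y(z)\bigr)+O(\eps^2).
\end{equation}

Let $[t,t+T]\subset[t_0,t_1]$. By \eqref{eq-main}, the derivative of $s\mapsto\mathcal R_{-s}\Pi z(t+s)$ is $O(\varrho+\eps)$ in $\h^{1/2}$. Furthermore $|z-\Pi z|_{1/2}\le2R/M$ on $B_{2R}$. So, for $0\le s\le T$,
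\[
|z(t+s)-\mathcal R_s\Pi z(t)|_{1/2}\le C\Bigl(\frac1M+T\varrho+T\eps\Bigr)\le\frac CM .
\]
By \eqref{eq-Y}, we obtain in $\ell^2$
\[
Y(z(t+s))-\overline Y(z(t+s))=Y(\mathcal R_s\Pi z(t))-\overline Y(z(t))+O(1/M),
\]
and the main term on the right has zero mean in $s$. We also have $b(t+s)=b(t)+O(\eps T)$. Since $\eps T^2M^2\le1$, it holds that $\eps T\le\varrho/M$. Thus the integral of \eqref{eq-diff} over $[t,t+T]$ is $O(\eps T\varrho/M)$.

We split $[t_0,t_1]$ into intervals of length $T$ and a shorter one, which contributes $O(\eps T\varrho)=O(\eps)$. Using \eqref{eq-L} and $|\overline G|\le1$, we find
\[
\frac{c_0}4\varrho^2\le C\eps+\frac{C\eps\varrho\,(t_1-t_0)}M .
\]
Since $\varrho^2\ge\eps^{1/2}M^{-2}$, the term $C\eps$ can be absorbed for small $\eps$. This proves \eqref{eq-claim}.

\smallskip
\emph{Step 3. Iteration.}
We start from $t_0=0$ and repeat the construction at each exit time. This gives times $t_0<t_1<\cdots$ and radii $\varrho_j\in[\eps^{1/4}/M,1/M]$. By \eqref{eq-claim}, only finitely many balls are left before time $t$, and the sum of their radii is at most $C\eps t/M$. The last ball has radius at most $1/M$. Hence
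\[
\|I(t)-I(0)\|\le\frac{C(1+\eps t)}M .
\]

\smallskip
\emph{Step 4. The energy norm.}
The quantity $(2\pi)^3|z|_{3/2}^2+H^*(I)+\eps G(z)$ is conserved, and $H^*$ is Lipschitz on $\mathcal I_{2R}$. Together with Step 3, this gives \eqref{eq-est} as long as $z$ stays in $B_{2R}$. If $c$ and $\eps^*$ are small, the right-hand side of \eqref{eq-est} is less than $R^2$ for $\eps t\le c/\eta(\eps)$. So the solution cannot reach the boundary of $B_{2R}$ during this time.
\end{proof}

\begin{remark}[Local perturbations]\label{rem-local}
Let $P(u)=\int_{\mathbb T}f(x,u)\,\dd x$ with $f\in\mathcal C^2(\mathbb T\times\R)$. Then a constant multiple of $G=P\circ\Phi^{-1}$ satisfies $(h_G)$.

Indeed, by (F1), (F2) and the Gagliardo--Nirenberg inequality, $\Phi$ and $\Phi^{-1}$ preserve boundedness between $H^1_0$ and $\h^{3/2}$. The set $\mathcal K=\Phi^{-1}(B_{2R})$ is therefore bounded in $H^1$, and it is compact in $L^2$. We have $X=\dd\Phi(u)[\partial_xf_u(x,u)]$. On $\mathcal K$, the map $u\mapsto\partial_xf_u(x,u)$ is bounded in $L^2$ and Lipschitz from $L^2$ to $H^{-1}$. It remains to apply (F1) with $s=0$ and $s=-1$, recalling that an analytic map and its differential are bounded and Lipschitz on compact sets.

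Thus Theorem~\ref{th-main} applies to every solution of \eqref{eq-intro} in $\mathcal C_tH^3_0\cap\mathcal C^1_tL^2$, as an a priori estimate whose constants depend only on $f$ and on $\|u(0)\|_{H^1}$.
\hfill$\lhd$
\end{remark}

\begin{remark}[Orbital stability of every torus]
Fix the initial datum, and let $\eps\to0$ with $\eps|t|\eta(\eps)\to0$. By \eqref{eq-est}, $I_n(t)\to I_n(0)$ for each $n$, and $\sum n^3I_n(t)\to\sum n^3I_n(0)$. By Scheff\'e's lemma, $\sum n^3|I_n(t)-I_n(0)|\to0$. The unperturbed torus through the initial datum is compact, so the $H^1$-distance of $u(t)$ from it tends to zero. This holds whatever the dimension and the resonances of the torus.
\hfill$\lhd$
\end{remark}

\section{Examples of fast drift}\label{sec-4}

For an integer $q\ge2$, let $\|G\|_{\mathcal C^q}$ be the supremum, over $z\in\h^{3/2}$ and $0\le j\le q$, of the norm of $\dd^jG(z)$ as a $j$-linear form on $\h^{-q}$. If $\|G\|_{\mathcal C^q}\le1$, then $X$ is smoothing and $(h_G)$ holds for every $R$. For $\rho>0$, let $\|G\|_\rho$ be the supremum of $|G|+|X|_{3/2}$ over the $\rho$-neighbourhood of $\h^{3/2}$ in its complexification.

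\begin{theorem}\label{th-drift}
There is an absolute constant $c_*>0$ and, for every $R>0$, there is $\delta>0$ with the following property. In each of the two cases below, for all sufficiently small $\eps$, there exist a real entire function $G$ of finitely many coordinates $\operatorname{Re}z_n,\operatorname{Im}z_n$, a solution of \eqref{eq-main} with $z(0)\in B_R$, and a time $t>0$ such that
\[
|I_2(t)-I_2(0)|\ge\delta .
\]
\begin{itemize}
\item[$(i)$] Given $q\ge2$, one can have $\|G\|_{\mathcal C^q}\le1$ and $t\le\eps^{-1}(\log(1/\eps))^{C_q}$, where $C_q$ does not depend on $\eps$.
\item[$(ii)$] Given $b\in(0,1]$ and $\rho=c_*\sqrt b\,R$, one can have $\|G\|_{\mathcal C^2}\le1$, $\|G\|_\rho\le1$ and $t\le\eps^{-1-b}$.
\end{itemize}
\end{theorem}

The construction depends on a small parameter $\gamma>0$, the speed of the drift. We put
\[
N=\lceil3\log(1/\gamma)\rceil
\]
and use only the modes $n\le2N$, all the others being zero. The constants $c,C$ may depend on $R$ but not on $\gamma$. We call a quantity \emph{negligible} if it is $O(N^{-j})$ for every $j$. In particular, every positive power of $\gamma$ is negligible.

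\subsection{A curve without returns}

Let $a>0$ be small, and define
\[
\ell_n=a\quad(n\le50),\qquad \ell_n=\frac{R^2}{20}\,n^{-7/2}N^{-1/2}\quad(50<n\le2N),
\]
\[
\mathcal Q=\prod_n[\ell_n,2\ell_n],\qquad \mathcal Q'=\prod_n[\ell_n/2,3\ell_n].
\]
On $\mathcal Q'$ we have $\|I\|\le Ca+CN^{-1/2}$. By (F2), we can fix $a$ so that, for large $N$, on $\mathcal Q'$
\begin{equation}\label{eq-box}
\sum_n n^3I_n\le R^2,\qquad\|\nabla H^*\|\le1,\qquad\|\dd^2H^*+6\,\mathrm{Id}\|\le\tfrac12,
\end{equation}
and $\dd^3H^*$ is bounded. Put $\delta=a/200$.

For $I^0\in\mathcal Q$ and $\sigma\in[0,1]$, define $I^\sigma$ by
\[
I^\sigma_2=I^0_2+2\delta\sigma,\qquad I^\sigma_n=I^0_n\quad(n\ge3),\qquad H(I^\sigma)=H(I^0).
\]
Since $\omega_1\ge200$ and $0<\omega_2/\omega_1\le9$, the last equation determines $I^\sigma_1$, with $|I^\sigma_1-I^0_1|\le18\delta$. The derivative of $I^\sigma$ with respect to $I^0$ in a direction $J$ differs from $J$ only in the first component. The difference is $(\omega(I^0)-\omega(I^\sigma))\cdot J/\omega_1(I^\sigma)$, which is at most $\delta\|J\|$ in modulus. Thus, $a$ being small,
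\begin{equation}\label{eq-twist}
\|\mathrm D_{I^0}[\omega(I^\sigma)]+6\,\mathrm{Id}\|\le1 .
\end{equation}

For $s\in[0,1/\gamma]$, we define the reference curve by
\[
I_*(s)=I^{\gamma s},\qquad \theta_*(s)=\int_0^s\omega(I_*(s'))\,\dd s',\qquad z_{*,n}(s)=\sqrt{I_{*,n}(s)}\,e^{i\theta_{*,n}(s)}.
\]
We set $\tau_1=\frac12(4\pi N)^{-3}$, so that $0<\omega_n\tau_1\le1$ for all $n\le2N$.

\begin{lemma}\label{lem-return}
There is an absolute constant $c_1>0$ such that, for small $\gamma$, the point $I^0\in\mathcal Q$ can be chosen so that
\[
|z_*(s)-z_*(s')|_{3/2}^2\ge
\begin{cases}
c_1R^2,&\text{if }|s-s'|\ge N^5,\\
cN^{-1/2},&\text{if }|s-s'|\ge\tau_1.
\end{cases}
\]
\end{lemma}

\begin{proof}
Let $\tau=s'-s>0$ and $\Delta=\theta_*(s')-\theta_*(s)$. We have
\begin{equation}\label{eq-dist}
|z_*(s)-z_*(s')|_{3/2}^2\ge\frac15\sum_n n^3\ell_n\operatorname{dist}(\Delta_n,2\pi\Z)^2 .
\end{equation}
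Choose $I^0$ uniformly at random in $\mathcal Q$. Let $\Sigma$ be a set of $m$ indices on which $\ell\le\ell_n\le12\ell$. We claim that, for fixed $s,s'$ and $0<\alpha\le1$,
\begin{equation}\label{eq-prob}
\mathbb P\Bigl(\operatorname{dist}(\Delta_\Sigma,2\pi\Z^m)\le\alpha\sqrt m\Bigr)\le\Bigl(\alpha\Bigl(84+\frac5{\tau\ell}\Bigr)\Bigr)^m .
\end{equation}
To see this, freeze the coordinates outside $\Sigma$. By \eqref{eq-twist}, the map $I^0_\Sigma\mapsto\Delta_\Sigma$ multiplies distances by factors in $[5\tau,7\tau]$. Its image lies in a ball of radius $84\tau\ell\sqrt m$. A ball of radius $y\sqrt m$ in $\R^m$ has volume at most $(5y)^m$. Hence at most $(84\tau\ell+5)^m$ lattice points lie within distance $\alpha\sqrt m$ of the image. Each of them excludes a set of $I^0_\Sigma$ of volume at most $(5\alpha)^m(5\tau)^{-m}$, out of a box of volume at least $\ell^m$. This gives \eqref{eq-prob}. We now distinguish three ranges, with $\tau_0=(4\pi)^{-3}$.

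\emph{The range $\tau\ge N^5$.} Take $\Sigma=\{N+1,\dots,2N\}$, $\ell=\ell_{2N}$ and $\alpha=1/300$. For large $N$ we have $\tau\ell\ge1$, so the probability in \eqref{eq-prob} is at most $e^{-N}$. A net of mesh $N^{-4}$ in the set of pairs $(s,s')$ has $O(\gamma^{-2}N^8)=o(e^N)$ points. Passing to the nearest point of the net changes each $\Delta_n$ by $O(1/N)$. Hence, with probability tending to $1$, the distance in \eqref{eq-prob} is at least $\sqrt N/600$ for all pairs in this range. By \eqref{eq-dist}, this gives the first bound.

\emph{The range $\tau_0\le\tau\le N^5$.} Take $\Sigma=\{1,\dots,50\}$ and $\alpha=N^{-1/4}$. The probability is $O(N^{-25/2})$. The vector $\Delta_\Sigma$ is Lipschitz in $\sigma=\gamma s$ with constant $CN^5$, and in $\tau$ with constant $C$. So a net of $O(N^{10}\alpha^{-2})=O(N^{21/2})$ points $(\sigma,\tau)$ determines it up to $\alpha/2$. With probability tending to $1$, the distance is at least $\alpha$ throughout this range, and \eqref{eq-dist} gives the second bound.

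\emph{The range $\tau_1\le\tau\le\tau_0$.} Let $n_*$ be the largest $n\le2N$ with $(2\pi n)^3\tau\le1$. Then $(2\pi n_*)^3\tau\ge1/8$, so $\Delta_n\in[1/100,2]$ for $n_*/2\le n\le n_*$. The sum of $n^3\ell_n$ over these indices is at least $cN^{-1/2}$. The second bound follows for every $I^0$.
\end{proof}

\subsection{The perturbation}

Fix $I^0$ as in Lemma~\ref{lem-return}. Let $\Pi$ now denote the projection on the first $2N$ coordinates, and define
\[
G_\gamma(z)=-\int_0^{1/\gamma}\exp\bigl(-\Lambda|\Pi z-z_*(s)|_{3/2}^2\bigr)\,\dd s,\qquad \Lambda=\frac{4N}{c_1R^2}.
\]
For a real point $z$, the set of $s$ with $|\Pi z-z_*(s)|_{3/2}^2<c_1R^2/4$ has diameter at most $N^5$. The remaining values of $s$ contribute at most $\gamma^{-1}e^{-N}\le1$. An imaginary part of norm at most $\rho$ multiplies the modulus of the integrand by at most $e^{\Lambda\rho^2}$. Hence $|G_\gamma|\le2N^5e^{\Lambda\rho^2}$ on the complex $\rho$-neighbourhood of $\h^{3/2}$, for every $\rho>0$.

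We apply Cauchy's estimates on the neighbourhoods of width $\Lambda^{-1/2}$ and $2\rho$. Since only $2N$ coordinates are involved, we get, for fixed $q,\rho$ and small $\gamma$,
\begin{equation}\label{eq-norms}
\|G_\gamma\|_{\mathcal C^q}\le N^{C(q)},\qquad\|G_\gamma\|_\rho\le N^Ce^{4\Lambda\rho^2}.
\end{equation}
In particular, the derivatives of $G_\gamma$ with respect to $(I,\theta)$, up to order three, are $O(N^C)$ for $I\in\mathcal Q'$. We write $\theta=(\theta_1,\vartheta)$ and $I=(I_1,J)$.

\begin{lemma}\label{lem-well}
Uniformly for $s\in[1,1/\gamma-1]$, the gradient $\partial_\theta G_\gamma(z_*(s))$ is negligible, and the matrix $\mathsf B(s)=\partial_\vartheta^2G_\gamma(z_*(s))$ satisfies $N^{-C}\le\mathsf B(s)\le N^C$.
\end{lemma}

\begin{proof}
Let $\omega=\omega(I_*(s))$ and $w_n=n^3I_{*,n}(s)$. We evaluate $G_\gamma$ at the point with actions $I_*(s)$ and angles $\theta_*(s)+\varphi$, and we study its first two derivatives at $\varphi=0$. Write the variable of integration as $s+\tau$.

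By Lemma~\ref{lem-return}, the region $|\tau|\ge\tau_1$ contributes $O(N^C(e^{-c\sqrt N}+\gamma^{-1}e^{-4N}))$, which is negligible. For $|\tau|\le\tau_1$, replacing $z_*(s+\tau)$ by $(e^{i\omega_n\tau}z_{*,n}(s))_n$ produces an error $O(N^C\gamma)$. So we may replace $G_\gamma$ by
\[
U(\varphi)=-\int_{-\tau_1}^{\tau_1}E(\varphi-\omega\tau)\,\dd\tau,\qquad E(\varphi)=\exp\Bigl(-2\Lambda\sum_nw_n(1-\cos\varphi_n)\Bigr).
\]
This function is even, so $\nabla U(0)=0$.

We have $\sum_nw_n\le R^2$, $\sum_{n>N}w_n\ge c$, and $\omega_n\tau_1\ge c$ for $n>N$. Therefore
\begin{equation}\label{eq-gauss}
e^{-C\Lambda(\tau/\tau_1)^2}\le E(\omega\tau)\le e^{-c\Lambda(\tau/\tau_1)^2},\qquad|\tau|\le\tau_1 .
\end{equation}
Let $\mathsf B_0=\nabla^2U(0)$. Then $\mathsf B_0\omega=-2\nabla E(\omega\tau_1)$ is negligible. Moreover
\[
\mathsf B_0\psi\cdot\psi=\int_{-\tau_1}^{\tau_1}E(\omega\tau)\Bigl[2\Lambda\sum_nw_n\psi_n^2\cos\omega_n\tau-4\Lambda^2\Bigl(\sum_nw_n\psi_n\sin\omega_n\tau\Bigr)^2\Bigr]\dd\tau .
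\]
Suppose that $\sum_nw_n\psi_n\omega_n=0$. Then we may replace $\sin\omega_n\tau$ by $\sin\omega_n\tau-\omega_n\tau$, whose modulus is at most $|\tau/\tau_1|^3$. Using $\cos\omega_n\tau\ge1/2$, the Cauchy--Schwarz inequality and \eqref{eq-gauss}, we get
\[
\mathsf B_0\psi\cdot\psi\ge\tau_1\bigl(c\Lambda^{1/2}-C\Lambda^{-3/2}\bigr)\sum_nw_n\psi_n^2\ge N^{-C}\|\psi\|^2 .
\]

Finally, any $\varphi$ can be written as $\psi+y\omega$, with $\psi$ as above and $|y|+\|\psi\|\le N^C\|\varphi\|$. If $\varphi_1=0$, then $|y|=|\psi_1|/\omega_1$, so that $\|\varphi\|\le N^C\|\psi\|$. Since $\mathsf B_0\omega$ is negligible, the lower bound for $\mathsf B(s)$ follows. The upper bound was noted after \eqref{eq-norms}.
\end{proof}

\subsection{A solution following the curve}

\begin{proposition}\label{prop-shadow}
There is $C_*>0$ such that, for small $\gamma$ and
\begin{equation}\label{eq-kappa}
N^{C_*}\gamma\le\kappa\le\gamma^{1/2},
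\end{equation}
the system with Hamiltonian $H+\kappa G_\gamma$ has a solution with $z(0)\in B_R$ and $I_2(t)-I_2(0)\ge\delta$ for some $0<t\le2/\gamma$.
\end{proposition}

\begin{proof}
The subspace $z=\Pi z$ is invariant. On it we work in the energy level $H+\kappa G_\gamma=H(I^0)$, near the reference curve.

Let $I_1=Z(J)$ be the solution of $H(I_1,J)=H(I^0)$. Its derivatives up to order three are $O(N^C)$, and $\nabla Z=-(\omega_n/\omega_1)_{n\ge2}$. Differentiating twice the equation for $Z$, we find
\[
\omega_1\,\nabla^2Z\,p\cdot p=-\dd^2H^*(\hat p,\hat p),\qquad \hat p=(\nabla Z\cdot p,\,p).
\]
By \eqref{eq-box}, the matrix $\mathsf A(s)=\omega_1(I_*(s))\nabla^2Z(J_*(s))$ satisfies $5\le\mathsf A(s)\le N^C$.

On the perturbed energy level, the implicit function theorem gives $I_1$ as a function of $(J,\theta)$, with $I_1=Z(J)+O(N^C\kappa)$. Since $\dot\theta_1>0$, we can take as independent variable the number $s$ defined by $\theta_{*,1}(s)=\theta_1$, the angles being lifted to $\R$. Then
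\[
\frac{\dd t}{\dd s}=\frac{\omega_1(I_*(s))}{\omega_1(I)+\kappa\,\partial_{I_1}G_\gamma}.
\]
Put $\varphi=\vartheta-\vartheta_*(s)$ and $p=J-J_*(s)$. Let $s\in[1,1/\gamma-1]$, $\|\varphi\|\le1$ and $\|p\|\le\sqrt\kappa$. In this region $I\in\mathcal Q'$ and $\dd t/\dd s=1+O(N^C\sqrt\kappa)$. By Taylor's formula and Lemma~\ref{lem-well}, Hamilton's equations reduce to
\begin{align*}
\frac{\dd\varphi}{\dd s}&=-\mathsf A(s)p+O(N^C\kappa),\\
\frac{\dd p}{\dd s}&=-\kappa\,\mathsf B(s)\varphi+O\bigl(N^C\kappa\|\varphi\|^2+\kappa\nu+\gamma\bigr),
\end{align*}
where $\nu$ is negligible. The term $\gamma$ comes from $\dd J_*/\dd s$.

For $0<\varrho<1$, set $\varphi=\varrho x$ and $p=-\varrho\sqrt\kappa\,y$, and use $\sqrt\kappa\,s$ as time. The system becomes
\[
(x,y)'=(\mathsf Ay,\mathsf Bx)+O\Bigl(N^C\varrho+\frac{\nu}{\varrho}+\frac{\gamma}{\kappa\varrho}\Bigr)\qquad\text{for }\|(x,y)\|\le1,
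\]
with a new negligible $\nu$. Fix $C_0$ such that $N^{-C_0}\le\mathsf A,\mathsf B\le N^{C_0}$. We choose first $\varrho=N^{-C_1}$ with $C_1$ large, and then $C_*$ large. In this way the remainder is at most $N^{-2C_0}/20$ for small $\gamma$.

Lemma~\ref{lem-bvp} provides a solution with $\|(x,y)\|\le1$ for all $s\in[1,1/\gamma-1]$. It corresponds to a solution of the full system, defined on a time interval of length at most $2/\gamma$. This solution lies in $B_R$ by \eqref{eq-box}. Along it, $I_2$ increases by $2\delta(1-2\gamma)+O(\sqrt\kappa)\ge\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-drift}]
For $(i)$, take $\gamma=\eps(\log(1/\eps))^{-C'}$, with $C'=C(q)+C_*+1$, and $G=N^{-C(q)}G_\gamma$. By \eqref{eq-norms}, $\|G\|_{\mathcal C^q}\le1$. Since $N\le4\log(1/\eps)$ for small $\eps$, the number $\kappa=\eps N^{-C(q)}$ satisfies \eqref{eq-kappa}. Proposition~\ref{prop-shadow} gives the conclusion with $C_q=C'+1$.

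For $(ii)$, let $c_*=(c_1/200)^{1/2}$. Then $4\Lambda\rho^2=2bN/25\le\frac b4\log(1/\gamma)$ for small $\gamma$. Take $\gamma=2\eps^{1+b}$ and $G=\gamma^{b/3}G_\gamma$. By \eqref{eq-norms}, both norms of $G$ are at most $1$ for small $\eps$. The number $\kappa=\eps\gamma^{b/3}$ is a constant times $\gamma^{\varsigma}$, where
\[
\varsigma=\frac1{1+b}+\frac b3\in\Bigl(\frac12,1\Bigr).
\]
So \eqref{eq-kappa} holds, and Proposition~\ref{prop-shadow} gives $t\le2/\gamma=\eps^{-1-b}$.
\end{proof}

\begin{remark}
Theorems~\ref{th-main} and~\ref{th-drift} show that, in the unit ball of each class $\mathcal C^q$, the stability time of $B_R$ lies between $\eps^{-1}(\log(1/\eps))^{1-o(1)}$ and $\eps^{-1}(\log(1/\eps))^{C_q}$. We do not determine the exact power of the logarithm. The perturbations of Theorem~\ref{th-drift} depend on $\eps$ and are not local. Our results therefore do not exclude longer times for a fixed local perturbation. Nor do they exclude a small power gain for analytic perturbations of fixed width $\rho$ on a fixed ball.
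\hfill$\lhd$
\end{remark}

\appendix
\section{Some auxiliary estimates}\label{app}

We first prove the estimates on the period integrals used in Section~\ref{sec-2}, keeping the notation introduced there. For $n\le m$, we define $\sigma_n>0$ by
\[
\sigma_n^2=-\frac{F''(\mu_n)}{F(\mu_n)}=-v''(\mu_n)\tanh h_n .
\]

\begin{lemma}\label{lem-est}
For every $n\le m$ it holds that $I_n\,v''(\mu_n)^2/A_{nn}\ge\sigma_n^2/6$. If all the heights are at most $h_*$, then $\|A\xi\|^2\le C\sum_n\sigma_n^2\xi_n^2$ for every $\xi\in\R^m$, where $C$ depends only on $h_*$.
\end{lemma}

\begin{proof}
The zeros $x_1<x_2<\cdots$ of $F$ are real, and $g_n\subset(x_n,x_{n+1})$. Fix $n$ and put $\beta_i=1/(\mu_n-x_i)$. By Hadamard's theorem and $F'(\mu_n)=0$,
\begin{equation}\label{eq-had}
\frac{F(\mu_n+t)}{F(\mu_n)}=\prod_i(1+t\beta_i)e^{-t\beta_i},\qquad\sum_i\beta_i^2=\sigma_n^2 .
\end{equation}
If $\sigma_n|t|\le1$, each factor is at least $1-t^2\beta_i^2\ge0$, so the product is at least $1-\sigma_n^2t^2$.

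Let $0<y<h_n$, and let $d_\pm(y)$ be the distances from $\mu_n$ of the two points of $g_n$ at which $v=y$. The above bound and the convexity of $\cosh$ give
\[
\sigma_n^2\,d_\pm(y)^2\ge1-\frac{\cosh y}{\cosh h_n}\ge\zeta\Bigl(1-\frac y{h_n}\Bigr),\qquad\zeta=1-\frac1{\cosh h_n}.
\]
(The first inequality is trivial if $\sigma_nd_\pm>1$.) Taking $y$ as the variable of integration, we find
\[
I_n=\frac2\pi\int_0^{h_n}(d_++d_-)\,\dd y\ge\frac{8h_n\sqrt\zeta}{3\pi\sigma_n},\qquad
A_{nn}=\frac2\pi\int_0^{h_n}\Bigl(\frac1{d_+}+\frac1{d_-}\Bigr)\dd y\le\frac{8h_n\sigma_n}{\pi\sqrt\zeta}.
\]
Hence
\[
\frac{I_n\,v''(\mu_n)^2}{A_{nn}}\ge\frac{\zeta\coth^2h_n}{3}\,\sigma_n^2=\frac{\cosh h_n}{3(1+\cosh h_n)}\,\sigma_n^2\ge\frac{\sigma_n^2}6 .
\]

For the second assertion, by Schur's test it suffices to bound the row and column sums of $|A_{jn}|/\sigma_n$. Since $h_n^2/\zeta\le h_n^2+2$, the diagonal entries are bounded. By \eqref{eq-had}, $1/\sigma_n$ does not exceed the distance from $\mu_n$ to $x_n$ or to $x_{n+1}$. So \eqref{eq-off} gives the column bound
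\[
\sum_{j\ne n}|A_{jn}|\le\frac{2h_*}\pi\Bigl(\frac1{\mu_n-x_n}+\frac1{x_{n+1}-\mu_n}\Bigr)\le\frac{4h_*}\pi\,\sigma_n .
\]

As for the rows, let $\lambda\in g_j$. For $n\neq j$, the intervals with centre $\mu_n$ and length $2/\sigma_n$ do not overlap, and they lie outside $(x_j,x_{j+1})$. By the convexity of $t\mapsto(t-\lambda)^{-2}$,
\[
\sum_{n\ne j}\frac1{\sigma_n(\lambda-\mu_n)^2}\le\frac12\Bigl(\frac1{\lambda-x_j}+\frac1{x_{j+1}-\lambda}\Bigr).
\]
Now apply \eqref{eq-had} with $n=j$ and $t=\lambda-\mu_j$. All the factors lie in $(0,1]$, and their product is at least $1/\cosh h_*$. Thus, for $x\in\{x_j,x_{j+1}\}$, the ratio $s=(\lambda-x)/(\mu_j-x)$ satisfies $se^{1-s}\ge1/\cosh h_*$. This confines $s$ to a compact subset of $(0,\infty)$ depending only on $h_*$. Therefore $\int_{g_j}|\lambda-x|^{-1}\dd\lambda\le C$, and \eqref{eq-off} yields $\sum_{n\ne j}|A_{jn}|/\sigma_n\le C$.
\end{proof}

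The last lemma is a standard consequence of hyperbolicity. We include the proof, because we need constants that depend neither on the dimension nor on the length of the interval.

\begin{lemma}\label{lem-bvp}
Let $K\ge1$, and let $[s_0,s_1]$ have length at least $1$. Let $\mathsf A(s),\mathsf B(s)$ be continuous symmetric matrices with $K^{-1}\le\mathsf A,\mathsf B\le K$. Write $w=(x,y)$, and let $f(s,w)$ be continuous on $[s_0,s_1]\times\{\|w\|\le1\}$, with $\|f\|\le1/(20K^2)$. Then the system
\[
w'=(\mathsf Ay,\mathsf Bx)+f(s,w)
\]
has a solution on $[s_0,s_1]$ with $\|w\|\le1$.
\end{lemma}

\begin{proof}
First let $f=f(s)$ with $\|f\|\le\alpha$, and let $w$ be a solution with $x(s_0)=x(s_1)=0$. Then
\[
(x\cdot y)'\ge K^{-1}\|w\|^2-\alpha\|w\| .
\]
Fix $\bar s\in[s_0,s_1]$, multiply by $W(s)=e^{-|s-\bar s|/K}$, and integrate by parts. Since $|W'|=W/K$ and $|x\cdot y|\le\|w\|^2/2$, we obtain
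\[
\frac1{2K}\int W\|w\|^2\le\alpha\int W\|w\|,\qquad\text{whence}\qquad\int W\|w\|^2\le8K^3\alpha^2 .
\]
So $\|w\|\le5K^2\alpha$ at some point within distance $1/K$ of $\bar s$. By Gronwall's lemma, $\|w(\bar s)\|\le20K^2\alpha$.

Taking $\alpha=0$ shows uniqueness, and hence solvability, for this linear boundary value problem. Its solution operator is compact on the space of continuous functions and has norm at most $20K^2$. The conclusion follows from Schauder's theorem in the unit ball of this space.
\end{proof}

\end{document}
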